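\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{Th}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{nt}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\LL}{\mathbb L}
\newcommand{\oo}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\bV}{\mathbf V}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\ul}{\underline{\lambda}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
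\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Fl}{Fl}

\begin{document}

\title{Sugawara construction, conformal blocks and good reduction of quantum representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $k\ge 2$, and let $p$ be a prime not dividing $2m(k+m)$. We prove that the $SU(m)$ quantum representations of level $k$ of the mapping class groups, taken with $p$-adic coefficients, all extend to \'etale local systems on the moduli stacks of curves in characteristic $p$ if and only if $p\equiv\pm1 \pmod{k+m}$. As a consequence, for $p\ge7$ and $g\ge2$ the fundamental group of $\M_g$ in characteristic $p$ has an infinite $p$-adic Lie quotient. Also, curves of genus $g$ carry a canonical infinite $p$-adic Lie tower of \'etale covers which has good reduction whenever the curve does. The proof integrates the Sugawara construction, for any simple group, to a projective action over $\Z_{(p)}$ of the automorphism group ind-scheme of the formal punctured disc.
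\end{abstract}

\section{Introduction}

Recall Grothendieck's specialization theorem \cite[Expos\'e~X]{SGA1}. Let $p$ be a prime, $\F$ an algebraic closure of $\F_p$, $W$ its ring of Witt vectors, and $K=W[1/p]$. Let $C$ be a smooth projective curve of genus $g\ge2$ over $\overline K$ with good reduction. Then every Galois \'etale cover of $C$ of degree prime to $p$ extends to an \'etale cover of the smooth model. Level structures of order prime to $p$ on the moduli stack of curves extend in the same way \cite[\S~5]{DM}. This fails when $p$ divides the degree. The cover with group $H_1(C,\Z/p)$ never extends, and the covers that do extend vary with the curve.

In this paper we find infinite towers of covers, of $p$-power degree from some point on, that extend for all curves at once. They come from conformal field theory.

Fix a field isomorphism $\overline K\simeq\C$. Let $\Mod_{g,n}=\pi_1(\M_{g,n}(\C))$ be the pure mapping class group. We say that a homomorphism $\Mod_{g,n}\to PGL_N(\C)$ {\em has good reduction at $p$} if it factors as
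\begin{equation}\label{good}
\Mod_{g,n}\longrightarrow \pi_1^{\rm et}(\M_{g,n}\otimes W)\longrightarrow PGL_N(\overline K),
\end{equation}
where the second arrow is $p$-adically continuous. Note that the prime of the coefficients is the residue characteristic of the base. For example, the action on the homology of the curve does not have good reduction.

Let $G$ be a split simple simply connected group with dual Coxeter number $h^\vee$. Fix a level $k\ge1$ and put $\kappa=k+h^\vee$. For dominant weights $\ul=(\lambda_1,\dots,\lambda_n)$ of level at most $k$, the conformal blocks form a vector bundle on $\M_{g,n}\otimes\Q$ with a projectively flat connection \cite{TUY}. Its monodromy is the {\em quantum representation}
$$
\tau_{g,\ul}\;:\;\Mod_{g,n}\longrightarrow PGL_N(\C).
$$
For $G=SL_m$ this is the Witten--Reshetikhin--Turaev representation \cite{AU2}.

Our main result is Theorem~\ref{main}. {\em Let $G=SL_m$, $k\ge2$ and $p\nmid 2m\kappa$. Then the representations $\tau_{g,\ul}$ have good reduction at $p$ for all $g$ and $\ul$ if and only if}
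$$
p\equiv\pm1 \pmod{\kappa}.
$$
There is no unspecified set of exceptional primes. So we can fix $p$, take $k=p-1$, and let $g$ be arbitrary. In Theorem~\ref{curves} we deduce the following for all $p\ge7$ and $g\ge2$. {\em The group $\pi_1^{\rm et}(\M_g\otimes\F)$ has an infinite $p$-adic Lie quotient. The profinite surface group of genus $g$ has an infinite $p$-adic Lie quotient, invariant under the mapping class group, which survives specialization to every smooth curve of characteristic $p$.} This includes the supersingular curves.

The proof starts from the group ind-scheme $\A$ of automorphisms of the formal punctured disc. It acts on curves with a formal parameter by regluing. In characteristic $0$ this is the Virasoro uniformization \cite{ADKP,BS}. Osipov showed that central extensions of $L\GG_m\rtimes\A$ act over $\Z$ on the determinant of cohomology \cite{O1} and on Deligne pairings \cite{O2}. These are line bundles. When $\GG_m$ is replaced by $G$, they are replaced by the bundles of conformal blocks. The action of $\A$ is then given by exponentials of Sugawara operators, and these have factorials in their denominators.

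In Theorem~\ref{sug} we show, for every $G$, that the denominators cancel at the primes satisfying the congruence~\eqref{adapted}. In Theorem~\ref{taylor} we use regluing to conclude that the connection on conformal blocks has $p$-integral Taylor series. In Theorem~\ref{padic} we show that its horizontal sections modulo powers of $p$ form a $p$-adic \'etale local system. For $G=SL_m$ we then identify this local system with the complex monodromy.

We mention the closest earlier work. Borcherds \cite{Bo} made an integral form of the Virasoro group act on the vertex algebras of even self-dual lattices. Irreducibility modulo $p$ of integrable modules of level one was studied by De Concini, Kac and Kazhdan \cite{DKK}, and Lai \cite{Lai} found many reducible ones at higher levels. Conformal blocks and their connections in characteristic $p$ are studied in \cite{BBMP,Gr,SV}. Those papers do not construct \'etale local systems. When $\tau_{0,\ul}$ has rank $2$ and its image is an arithmetic triangle group, Theorem~\ref{main} reflects the good reduction of Shimura curves away from the level. Quantum representations of surface groups were introduced by Koberda and Santharoubane \cite{KS}. The idea of applying a tensor functor to a whole modular functor, which we use in Section~\ref{last}, comes from Godfard's work on Hodge structures \cite{Go1,Go2}.

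\medskip
{\bf Organization of the paper.}
Section~\ref{sec-mod} proves that the standard lattices in integrable modules are self-dual. Section~\ref{sec-sug} constructs the action of $\A$ on these lattices. Section~\ref{sec-blocks} applies it to conformal blocks. Section~\ref{sec-strat} passes from integral Taylor series to $p$-adic local systems. Section~\ref{last} proves the theorems on good reduction.

\medskip
{\bf Notation and terminology.}
We put $R=\Z_{(p)}$ and write $\ord$ for the $p$-adic valuation. The invariant form on the Lie algebra $\g$ of $G$ is normalized so that long roots have square $2$. For a root $\beta$ put $d_\beta=2/(\beta,\beta)$. Let $d$ be the largest $d_\beta$, and let $z$ be the order of the centre of $G$. We call $p$ {\em adapted} if
\begin{equation}\label{adapted}
p\equiv\pm1\pmod{d\kappa}\qquad\mbox{and}\qquad p\nmid 2z .
\end{equation}
An adapted prime does not divide $r=4zd\kappa$.

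\section{Integrable modules over $\Z_{(p)}$}\label{sec-mod}

Let $\lambda$ be a dominant weight of level at most $k$, and let $\Lambda$ be the corresponding affine weight of level $k$. Consider the irreducible module over the affine Lie algebra $\hat\g_\Q$ with highest weight vector $v$ of weight $\Lambda$. Let $e_\beta\in\g$ be the Chevalley root vectors. We denote by $V=V(\lambda)$ the smallest $R$-submodule that contains $v$ and is stable under the divided powers of all $e_\beta\otimes t^j$. Its weight spaces $V_\nu$ are free of finite rank. The contravariant form with $(v,v)=1$ is positive definite and takes values in $R$ on $V$. In this section we compute its determinants.

\subsection{A vanishing lemma}

Let $\Fl$ be the affine flag variety of $G$ over $R$, and let $\mathcal L_\lambda$ be the line bundle on it attached to $\Lambda$. We use the following facts, see \cite{Ma}, \cite{Fa} and \cite[\S\S~8--9]{PR}. The ind-scheme $\Fl$ is a filtered union of projective Schubert schemes $X$. We have $H^i(X,\mathcal L_\lambda)=0$ for $i>0$. The duals of the modules $H^0(X,\mathcal L_\lambda)$ are direct summands of $V$, and their union is $V$. These statements commute with base change.

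Let $\Gamma(A)$ be the group of elements of $G(A[t^{-1}])$ whose value at $t=\infty$ lies in the negative unipotent subgroup. Define $\hat\Gamma(A)\subset G(A[[t^{-1}]])$ in the same way. The group $\Gamma$ acts on $(\Fl,\mathcal L_\lambda)$. Its Lie algebra $\n$ is the sum of the negative root spaces of $\hat\g$.

The ring $\oo(\hat\Gamma)$ is a polynomial ring. It is graded by the characters of the maximal torus $\hat T$ of the affine Kac--Moody group, and the weights of its generators are the positive roots. The ind-scheme $\Gamma$ is a union of closed subschemes of $\hat\Gamma$, and it is dense in $\hat\Gamma$. Hence the two groups have the same functions of any given weight. Let $U$ be the graded dual of $\oo(\hat\Gamma)$. It follows that the algebra $U$ acts on $V$, extending the action of $\n$. For the filtration of $U$ by the order of a distribution, the associated graded algebra is the divided power algebra of $\n$.

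The proof of the next lemma uses Teleman's method of weights on strata \cite{Te}.

\begin{lemma}\label{van}
Let $\mu\ne\Lambda$ be a dominant affine weight. Then $\Tor_i^{U/p}(\F_p,V/p)_\mu=0$ for all $i$.
\end{lemma}
\begin{proof}
We work over $\F_p$. The quotient $\mathcal Z=\Gamma\backslash\Fl$ is a smooth algebraic stack. It classifies $G$-bundles on $\mathbb P^1$ with a Borel reduction at $0$ and a unipotent reduction at $\infty$. Let $H^*$ be the cohomology on $[\mathcal Z/\hat T]$ of $\mathcal L_\lambda$ twisted by the character $\mu$.

By descent along $\Fl\to\mathcal Z$ and the facts above, $H^*$ is computed by the part of weight $-\mu$ of the complex with terms $\oo(\hat\Gamma)^{\otimes i}\otimes V^\vee$. Here $V^\vee$ is the graded dual. This part is dual to the part of weight $\mu$ of the bar complex of the $U$-module $V$. So we must show that $H^*=0$.

By the Birkhoff decomposition, $\mathcal Z$ has one stratum $B\Gamma_w$ for each element $w$ of the affine Weyl group. Let $\Phi_w$ be the set of roots $\alpha>0$ with $w^{-1}\alpha<0$. The group $\Gamma_w$ is unipotent with roots $-\Phi_w$. The normal space $N_w$ of the stratum has weights $\Phi_w$. The fibre of $\mathcal L_\lambda$ has weight $-w\Lambda$. The local cohomology sheaf along the stratum has the same weights as the product of this fibre with $\det N_w\otimes\mathop{\rm Sym}N_w$. Compute its $\Gamma_w$-cohomology by the standard complex. We see that the stratum can contribute to $H^*$ only if
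$$
\mu=w\Lambda-\sum_{\alpha\in\Phi_w}n_\alpha\alpha\qquad\mbox{with all } n_\alpha\ge1 .
$$
For $w=1$ this says $\mu=\Lambda$. For $w\neq1$ it gives $w^{-1}\mu>\Lambda$, while dominance gives $w^{-1}\mu\le\mu\le w\Lambda\le\Lambda$. So no stratum contributes. Hence the cohomology vanishes on every open finite union of strata, and so on the whole stack.
\end{proof}

\subsection{Determinants of the contravariant form}

Let $\rho$ be the affine Weyl vector. Put $\ve(\nu)=(-1)^{\ell(w)}$ if $\nu=w(\Lambda+\rho)$ for some $w$, and $\ve(\nu)=0$ otherwise. Let $\det V_\nu$ be the Gram determinant of a basis of $V_\nu$. Put
$$
\Delta=\prod_{\alpha>0}(1-e^{-\alpha})^{\mult\alpha},\qquad J=\sum_\nu\ord(\det V_\nu)\,e^\nu .
$$
The Weyl--Kac formula says that $\Delta\ch V=\sum_\nu\ve(\nu+\rho)e^\nu$.

The following lemma is an affine analogue of Jantzen's sum formula. For Chevalley groups, a proof of that formula by analytic torsion was given in \cite{KK}.

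\begin{lemma}\label{sum}
Suppose that $p\nmid zd$. Let $\mu<\Lambda$ be dominant, and put $b=\frac12(|\Lambda+\rho|^2-|\mu+\rho|^2)>0$. The coefficient of $e^\mu$ in $\Delta J$ is
\begin{equation}\label{sumf}
\sum_{\alpha>0}\ \sum_{j\ge1}\ \mult(\alpha)\ \ve(\mu+\rho+j\alpha)\,(\ord b-2\ord j).
\end{equation}
\end{lemma}
\begin{proof}
Let $C_i=(\bigwedge^i\n\otimes V)_\mu$ be the standard complex for the homology of $\n$. Give it the positive definite form induced by the contravariant forms on $\n$ and $V$. By the formula of Kostant, Garland and Kumar \cite[\S~3.4]{Ku}, the Laplacian $\partial\partial^*+\partial^*\partial$ equals the scalar $b$. So the homology is finite, and $\partial$ multiplies the form by $b$ on the orthogonal complement of its kernel. Comparing Gram determinants, we get
\begin{equation}\label{tors}
\sum_i(-1)^i\ord(\det C_i)=\ord b\,\sum_i(-1)^{i-1}i\rk C_i\;-\;2\chi(C),
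\end{equation}
where $\chi(C)=\sum_i(-1)^i\mathop{\rm length}H_i(C)$.

The form on $\n$ is unimodular because $p\nmid zd$. Hence the left side of~\eqref{tors} is the coefficient of $e^\mu$ in $\Delta J$. Next,
$$
\sum_i(-1)^{i-1}i\,\ch{\textstyle\bigwedge^i}\n=\Delta\sum_{\alpha>0}\sum_{j\ge1}\mult(\alpha)\,e^{-j\alpha}.
$$
Together with the Weyl--Kac formula, this gives the terms of~\eqref{sumf} containing $\ord b$.

It remains to find $\chi(C)$. First consider the complex $D=\bigwedge\n\otimes U$ for the homology of $\n$ with coefficients in $U$. Choose a weight basis $\{x\}$ of $\n$. The associated graded complex of $D$ is a direct sum indexed by the monomials $\prod x^{j_x}$. The summand of a monomial is the tensor product of the complexes $R\xrightarrow{\,j_x\,}R$ over the $x$ with $j_x>0$. Its $\chi$ is $\ord j_x$ if there is one factor, and $0$ if there are several. So for $\gamma\ne0$ the homology of $D_{-\gamma}$ is finite, and
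$$
\chi(D_{-\gamma})=\sum_{j\alpha=\gamma}\mult(\alpha)\ord j .
$$
Now take a minimal graded free resolution $U\otimes P_\bullet$ of $V$. We have $\sum(-1)^i\ch P_i=\Delta\ch V$. By Lemma~\ref{van}, $(P_i)_\mu=0$ for all $i$. Thus $C$ is quasi-isomorphic to a finite iterated extension of the complexes $D_{-\gamma}\otimes(P_i)_{\mu+\gamma}[i]$ with $\gamma\ne0$. Therefore
$$
\chi(C)=\sum_{\alpha>0}\sum_{j\ge1}\mult(\alpha)\,\ve(\mu+\rho+j\alpha)\ord j . \qedhere
$$
\end{proof}

\begin{prop}\label{unimod}
If $p$ is adapted, then the contravariant form is unimodular on every weight space of $V$.
\end{prop}
\begin{proof}
The series $J$ is invariant under the affine Weyl group, since the simple reflections lift to isometries of $V$. Suppose that $J\neq0$, and let $\mu$ be maximal in its support. Then $\mu$ is dominant, $\mu<\Lambda$, and $e^\mu$ has a non-zero coefficient in $\Delta J$. So it is enough to show that~\eqref{sumf} vanishes.

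Let $\alpha=l\delta$ be an imaginary root. The weight $\mu+\rho+jl\delta$ is dominant, so it contributes only if $\mu=\Lambda-jl\delta$. Then $b=\kappa jl$, and the term is $(\rk G)(\ord l-\ord j)$. These terms cancel under $j\leftrightarrow l$.

Let $\alpha=\beta+l\delta$ be a real root, and put $j'=j+\langle\mu+\rho,\alpha^\vee\rangle$. If $\ve(\mu+\rho+j\alpha)\ne0$, then $\mu+\rho+j\alpha$ has the same norm as $\Lambda+\rho$. This condition means that $jj'=d_\beta b$. The last factor in~\eqref{sumf} is then $\ord j'-\ord j$. A weight of level $\kappa$ with this norm is determined by its finite part. As a function $\bar\ve$ of the finite part, $\ve$ is periodic under $\kappa Q^\vee$, where $Q^\vee$ is the coroot lattice.

Let $x$ be the finite part of $\mu+\rho$. Let $\mathcal T$ be the finite set of triples $(\beta,j,j')$, where $\beta$ is a root of $G$ and $j,j'$ are positive integers with
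$$
jj'=d_\beta b,\qquad j'-j\equiv\langle x,\beta^\vee\rangle\pmod{d_\beta\kappa}.
$$
A triple determines a real root $\alpha$ as above, and $\alpha>0$ exactly when $j'>j$. The map $(\beta,j,j')\mapsto(-\beta,j',j)$ replaces $\alpha$ by $-\alpha$ and reflects $\mu+\rho+j\alpha$ in $\alpha$. Hence the real roots contribute
\begin{equation}\label{real}
\frac12\sum_{(\beta,j,j')\in\mathcal T}\bar\ve(x+j\beta)\,(\ord j'-\ord j).
\end{equation}
Write $j=p^uj_0$ and $j'=p^{u'}j_0'$ with $j_0,j_0'$ prime to $p$. Since $p$ is adapted, $p^{u'-u}\equiv\eta\pmod{d\kappa}$ for a sign $\eta$. The map
$$
(\beta,j,j')\longmapsto(\eta\beta,\;p^{u'}j_0,\;p^uj_0')
$$
is an involution of $\mathcal T$. It preserves $x+j\beta$ modulo $\kappa Q^\vee$, because $d_\beta\beta=\beta^\vee$. It changes the sign of $\ord j'-\ord j$. So~\eqref{real} is zero.
\end{proof}

\section{Sugawara construction and the group ind-scheme $\A$}\label{sec-sug}

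For a commutative ring $A$, let $\A(A)$ be the group of continuous $A$-algebra automorphisms of $A((t))$. It has two subgroups:
\begin{align*}
\A_0(A)&=\{\vp:\ \vp(t)=a_1t+a_2t^2+\dots,\ a_1\in A^*\},\\
\A_-(A)&=\{\vp:\ \vp(t)=t+a_0+a_{-1}t^{-1}+\dots+a_{-l}t^{-l},\ \mbox{all } a_i \mbox{ nilpotent}\}.
\end{align*}
Every $\vp$ is uniquely a product $\vp_-\vp_0$ of elements of these subgroups. The functor $\A$ is a filtered union of affine schemes that are flat over $\Z$. See \cite[\S~2]{O1} for these facts.

Let $A$ be a $\Q$-algebra, and let $L_j$ be the Sugawara operators on $V\otimes A$. Their central charge is $c=k\dim\g/\kappa$. We have $L_0v=h_\lambda v$, where $h_\lambda=(\lambda,\lambda+2\rho)/2\kappa$. The $L_j$ with $j<0$ exponentiate to an action $S$ of $\A_-(A)$. The $L_j$ with $j>0$, together with the grading $L_0-h_\lambda$, exponentiate to an action $S$ of $\A_0(A)$. Put $S(\vp)=S(\vp_-)S(\vp_0)$. Then
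\begin{equation}\label{conj}
S(\vp)\,(y\otimes f)\,S(\vp)^{-1}=y\otimes\vp(f)\qquad\mbox{for } y\in\g,\ f\in A((t)).
\end{equation}

\begin{Th}\label{sug}
Let $p$ be adapted. The operators $S(\vp)$ extend uniquely to automorphisms of $V\otimes A$, defined functorially for all $R$-algebras $A$ and all $\vp\in\A(A)$. They give a representation on $V$ of a central extension of $\A$ by $\GG_m$ over $R$.
\end{Th}
\begin{proof}
By the flatness of $\A$, we may assume that $A$ is flat over $R$. We must show that $S(\vp)$ preserves $V\otimes A$ inside $V\otimes A\otimes\Q$.

Let $\mathcal U$ be the $A$-algebra of operators generated by the divided powers of $e_\beta\otimes f$, where $f\in A((t))$. For fixed $\beta$ the operators $e_\beta\otimes t^j$ commute with each other. Hence $\mathcal U$ preserves $V\otimes A$, and $V\otimes A=\mathcal Uv$. By~\eqref{conj}, $S(\vp)$ normalizes $\mathcal U$.

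If $\vp\in\A_0(A)$, then $S(\vp)v=v$, and the claim follows.

If $\vp\in\A_-(A)$, then $(v,S(\vp)u)=(v,u)$ for all $u$. Let $y$ be a product of divided powers of operators $e_\beta\otimes t^j$. Its adjoint $y^*$ is again such a product. For $u\in V\otimes A$ we get
$$
(yv,\,S(\vp)u)=(v,\,y^*S(\vp)u)=\big(v,\ S(\vp)^{-1}y^*S(\vp)\,u\big)\in A .
$$
The vectors $yv$ span $V$. By Proposition~\ref{unimod}, $S(\vp)u\in V\otimes A$.

In both cases the same applies to $\vp^{-1}$. So all $S(\vp)$ are automorphisms of $V\otimes A$. By~\eqref{conj} and Schur's lemma, $S(\vp)S(\psi)S(\vp\psi)^{-1}$ is a scalar. It lies in $A^*$, and it is the $2$-cocycle of the central extension.
\end{proof}

\section{Conformal blocks and regluing}\label{sec-blocks}

In this section $p$ is adapted. We fix $g$ and $\ul=(\lambda_1,\dots,\lambda_n)$ with $2g-2+n>0$, and we put $V_{\ul}=\bigotimes_iV(\lambda_i)$.

\subsection{The lattice of conformal blocks}

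Let $n\ge1$. A {\em framed curve} over an $R$-algebra $A$ is a point $C$ of $\M_{g,n}(A)$ together with a local equation $t_i$ of each marked section. Let $C^\circ$ be the complement of the sections. For $A$ flat over $R$, let $\V(C)$ be the module of linear maps $V_{\ul}\to A$ that are invariant under $\g\otimes\oo(C^\circ)$. When $A$ is a $\Q$-algebra, this is the usual module of conformal blocks. It is then finite projective and commutes with base change \cite{TUY}.

Let $\Bun_C$ be the stack of $G$-bundles on $C$ with Borel reductions at the marked sections. It is smooth over $A$ with irreducible fibres. The uniformization map $\Fl^n_A\to\Bun_C$ has sections \'etale locally \cite{DS}. The external product of the $\mathcal L_{\lambda_i}$ descends to a line bundle $\mathcal L$ on $\Bun_C$ \cite{Fa}. Over $\Q$, pullback identifies $H^0(\Bun_C,\mathcal L)$ with the conformal blocks \cite{LS,La}.

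\begin{lemma}\label{latt}
Let $A$ be smooth over $R$. Then $\V(C)=H^0(\Bun_C,\mathcal L)$. This module is finitely generated, and $\V(C)\otimes\Q=\V(C\otimes\Q)$.
\end{lemma}
\begin{proof}
The stack $\Bun_C$ is regular. Its fibre over $p$ is reduced and has finitely many components. So every section $s$ of $\mathcal L$ over $\Bun_C\otimes\Q$ becomes regular after multiplication by a power of $p$. By uniformization, $s$ is regular if and only if its pullback to $\Fl^n_A$ is regular. The latter means that the corresponding functional takes values in $A$ on $V_{\ul}$. This proves the two equalities. Finitely many vectors of $V_{\ul}$ generate the coinvariants over $A\otimes\Q$. Evaluation on them embeds $\V(C)$ in a finite free $A$-module.
\end{proof}

The modules $\V(C)$ glue to a coherent sheaf $\V$ on $\M_{g,n}\otimes R$, namely the direct image of $\mathcal L$. This description also defines $\V$ for $n=0$. In that case we compute $\V$ \'etale locally by adding a marked point of weight $0$.

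Let $\mathcal H$ be the Hodge line bundle, and let $\omega_i$ be the cotangent line at the $i$-th point. Let $\X_{g,n}$ be the stack obtained from $\overline\M_{g,n}\otimes\Z_p$ by taking $r$-th roots along the branches of the boundary, and $r$-th roots of $\omega_1,\dots,\omega_n$ and of $\mathcal H^{-2}$. It is a smooth proper Deligne--Mumford stack over $\Z_p$ with geometrically connected fibres \cite{Ch}. Over $\C$ it is the stack $\overline\M_g^n(r,r)$ of \cite[\S~2]{Go2}. Let $\X^\circ_{g,n}$ be the locus of smooth curves. On it we consider the sheaf
\begin{equation}\label{flatb}
\bV_{g,\ul}=\V\otimes\mathcal H^{c/2}\otimes\bigotimes_i\omega_i^{h_{\lambda_i}} .
\end{equation}
In characteristic $0$ it carries a flat connection. By the sewing theorem, it extends to a flat bundle without singularities on $\X_{g,n}\otimes\C$. See \cite{TUY}, \cite[Chapters~6--7]{BK} and \cite[\S~2]{Go1}. The projectivized monodromy of this flat bundle is $\tau_{g,\ul}$.

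\subsection{Integrality of parallel transport}

Let $P$ be an $R$-algebra with a nilpotent ideal $I$. Let $C_1,C_2$ be framed curves over $P$ that are identified modulo $I$. The curves $C_1^\circ$ and $C_2^\circ$ are smooth and affine. So the identification lifts to an isomorphism $\theta:\oo(C_1^\circ)\to\oo(C_2^\circ)$ of $P$-algebras. Let $\vp_i\in\A(P)$ send $t$ to the Laurent expansion of $\theta(t_i)$ at the $i$-th point. Since $t_i$ is an \'etale coordinate, $\vp_i$ carries the expansion of any $f$ to the expansion of $\theta(f)$. Thus $C_2$ is obtained from $C_1$ by regluing with $\vp_1,\dots,\vp_n$, and $\vp_i\equiv{\rm id}$ modulo $I$.

By \cite[\S~6]{O1}, regluing lifts over $\Z$ to an action of the determinant central extension of $\A$ on $\mathcal H$. This extension splits over $\A_0$, which preserves $P[[t]]$. It also splits over $\A_-$, which preserves the complement $t^{-1}P[t^{-1}]$. Both splittings are defined over $\Z$. They commute with rescaling of $t$, so their derivatives are the standard Virasoro generators. Lifting each $\vp_i=(\vp_i)_-(\vp_i)_0$ by these splittings, we obtain an isomorphism $\mathcal H(C_1)\to\mathcal H(C_2)$. In bases that agree modulo $I$, it is given by an element $u_0\in1+I$.

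Now let $P$ be a $\Q$-algebra. By~\eqref{conj}, the operator $\bigotimes S(\vp_i)$ induces an isomorphism $\V(C_1)\to\V(C_2)$. Trivialize $\omega_i$ by $dt_i$. Parallel transport in~\eqref{flatb} from $C_1$ to $C_2$ is then
\begin{equation}\label{transport}
\psi\longmapsto u_0^{c/2}\,\prod_iu_i^{h_{\lambda_i}}\cdot\psi\circ\bigotimes_iS(\vp_i)^{-1}.
\end{equation}
Here $u_i\in1+I$ is the unit by which $(\vp_i)_0$ rescales $\omega_i$. The factor $u_i^{h_{\lambda_i}}$ restores the constant that we removed from $L_0$. To first order, formula~\eqref{transport} is the definition of the connection \cite{TUY}, \cite[Chapter~17]{FB}. In general, write $\vp_i=\exp\xi_i$ and reglue by $\exp(s\xi_i)$ over $P[s]$. The central charges cancel, so~\eqref{transport} is a group action. The transported sections are therefore horizontal in $s$, and we put $s=1$.

A {\em stratified bundle} on a smooth stack over $\Z_p$ or $\F_p$ is a vector bundle with an action of all differential operators, including the divided powers $\partial^j/j!$. Equivalently, it has Taylor isomorphisms on all infinitesimal neighbourhoods of the diagonal, satisfying the cocycle condition.

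\begin{Th}\label{taylor}
Let $p$ be adapted. The sheaf $\bV_{g,\ul}$, with its connection, extends to a stratified bundle on $\X_{g,n}$ over $\Z_p$.
\end{Th}
\begin{proof}
Let $C$ be a framed curve over a smooth $R$-algebra $A$. Let $P$ be the ring of an infinitesimal neighbourhood of the diagonal of $\mathop{\rm Spec}A$, and let $C_1,C_2$ be the two pullbacks of $C$. The ring $P$ is finite projective over $A$ for both structures. Hence $\V(C_1)$ and $\V(C_2)$ are the two pullbacks of $\V(C)$.

The elements $\vp_i$ and $u_i$ are defined over $P$. The operators $S(\vp_i)$ are integral by Theorem~\ref{sug}. The exponents $c/2$ and $h_{\lambda_i}$ lie in $R$, so the binomial series in~\eqref{transport} have coefficients in $R$. Thus~\eqref{transport} maps $\V(C_1)$ onto $\V(C_2)$. This means that $\bV_{g,\ul}$ on $\X_{g,n}^\circ$ is stable under all differential operators.

The flat extension over $\X_{g,n}\otimes\C$ is unique, so it descends to $\Q_p$. By Lemma~\ref{latt} it glues with $\bV_{g,\ul}$. We get a torsion-free coherent sheaf on $\X_{g,n}^\circ\cup(\X_{g,n}\otimes\Q_p)$. The complement of this open substack has codimension at least $2$. So the direct image $E$ on $\X_{g,n}$ is coherent. It has no $p$-torsion, and all differential operators act on it. A coherent sheaf with such an action on a smooth variety over a field is locally free. Hence $E/p$ is locally free, and so is $E$.
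\end{proof}

\section{Stratified bundles and $p$-adic local systems}\label{sec-strat}

For projective varieties the following lemma is known, see \cite{BrK,EM,EK}. We repeat the argument and extend it to stacks. It is essential that the base field is finite.

\begin{lemma}\label{finite}
Let $E$ be a stratified bundle on a smooth proper Deligne--Mumford stack $Z$ over $\F_p$. Then $E$ has a basis of horizontal sections on some finite \'etale cover of $Z$.
\end{lemma}
\begin{proof}
We may assume that $Z$ is connected. First let $Z$ be a projective variety. By Katz's theorem \cite[Theorem~1.3]{Gi}, the stratification is a sequence of bundles $E_0=E,E_1,\dots$ with isomorphisms $F^*E_{i+1}\simeq E_i$, where $F$ is the Frobenius. The Chern classes of $E_i$ are infinitely $p$-divisible, hence numerically trivial. Also $\mu_{\max}(E_i)\le p^{-i}\mu_{\max}(E_0)$. By Langer's theorem \cite[Theorem~4.2]{Lan}, the $E_i$ form a bounded family. They are all defined over $\F_p$, so they fall into finitely many isomorphism classes.

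One class occurs infinitely often. It is periodic under $F^*$, so it becomes trivial on a finite \'etale cover \cite{LSt}. Every $E_i$ is a Frobenius pullback of a bundle in this class. So all $E_i$ are trivial on this cover. There the maps $H^0(E_{i+1})\to H^0(E_i)$ are bijective, and hence all global sections of $E$ are horizontal.

In general, Chow's lemma \cite{Ol} and de Jong's theorem \cite{dJ} give a proper, surjective, generically finite morphism $Y\to Z$ from a smooth projective variety. By the first case we may assume that $E$ has a horizontal basis on $Y$. Extend scalars to $\F$. Let $x$ be a closed point of an \'etale chart of $Z$. Over the completed local ring at $x$, the bundle $E$ has a horizontal basis. Its pullback to the completion of $Y$ at a point above $x$ differs from the global basis by a constant matrix. The map of completed local rings is injective, because $Y\to Z$ is dominant and $Z$ is smooth. So the coordinates of the formal basis are algebraic over the function field of the chart. They therefore lie in the henselization at $x$.

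Thus the horizontal sections of $E$ form a locally constant \'etale sheaf of $\F$-vector spaces of dimension $\rk E$. Since $Z$ is normal, this sheaf becomes constant on a finite \'etale cover. The cover and the basis are defined over a finite field.
\end{proof}

Let $\X$ be a smooth proper Deligne--Mumford stack over $\Z_p$ with geometrically connected fibres, and let $x\in\X(W)$. By the Grothendieck existence theorem \cite{Ol} we have $\pi_1^{\rm et}(\X\otimes\F)=\pi_1^{\rm et}(\X\otimes W)$. The group $\pi_1(\X(\C))$ maps to this group with dense image. We call a flat bundle on $\X\otimes\C$ {\em integral} if it comes from a stratified bundle on $\X$.

\begin{prop}\label{RH}
Let $E$ be a stratified bundle on $\X$.
\begin{enumerate}
\item The horizontal sections of the sheaves $E\otimes W/p^j$ form a continuous representation $\tau_E:\pi_1^{\rm et}(\X\otimes\F)\to GL(E_x)$. The bundle associated with $\tau_E$ modulo $p^j$ is $E\otimes W/p^j$.
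\item Let $\LL(E_\C)$ be the local system on $\X(\C)$ given by $\tau_E\otimes_W\C$. Then $\LL$ is a $\C$-linear tensor functor on integral flat bundles. It commutes with pullback along morphisms defined over $W$. If $\X$ has relative dimension $0$, it is the usual functor of horizontal sections.
\item The image of $\tau_E$ and the complex monodromy group of $E_\C$ have the same Zariski closure in $GL(E_x\otimes\C)$.
\end{enumerate}
\end{prop}
\begin{proof}
{\it 1.} We show by induction on $j$ that $E/p^j$ has a horizontal basis on a finite \'etale cover. For $j=1$ this is Lemma~\ref{finite}. Let $s$ be a horizontal section of $E/p^j$ on some cover. Its lifts to $E/p^{j+1}$ form a torsor under $E/p$, and the Taylor isomorphisms preserve this torsor. So it defines an extension of stratified bundles
$$
0\longrightarrow E/p\longrightarrow E'\longrightarrow\oo/p\longrightarrow0 .
$$
The horizontal lifts of $s$ are the horizontal splittings of this extension. By Lemma~\ref{finite} applied to $E'$, they exist on a further cover. This completes the induction. The horizontal functions modulo $p^j$ are the constants $W/p^j$, and item~1 follows.

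{\it 2.} The construction commutes with tensor products, duals and pullbacks. A horizontal morphism $E_\C\to E'_\C$ is a $\C$-linear combination of horizontal morphisms defined over $K$. Each of these is defined over $W$ after multiplication by a power of $p$. It then commutes with all differential operators, since there is no $p$-torsion. So it induces a morphism of representations. In relative dimension $0$ both functors give the fibre with the action of the stabilizer.

{\it 3.} By Chevalley's theorem, each Zariski closure is determined by its invariant subspaces in all tensor constructions on $E_x$. Since $\X$ is proper, the closure of the complex monodromy is the differential Galois group, which is defined over $K$. So it is enough to show, for any stratified $E$, that a subspace of $E_x\otimes K$ is $\tau_E$-invariant exactly when it is the fibre of a horizontal subbundle of $E_K$.

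An invariant subspace gives a horizontal subbundle of the formal completion of $E$. This subbundle is algebraic by the existence theorem. Conversely, intersect a horizontal subbundle of $E_K$ with $E_W$. As in the proof of Theorem~\ref{taylor}, the intersection and the quotient by it are stratified bundles. Modulo $p^j$, on a cover where $E$ is trivial, a stratified subbundle is spanned by constant sections. Hence its fibre is invariant.
\end{proof}

Theorem~\ref{taylor} and Proposition~\ref{RH} give the following result for every simple group $G$.

\begin{Th}\label{padic}
Let $p$ be adapted. For all $g$ and $\ul$, the horizontal sections of $\bV_{g,\ul}$ modulo powers of $p$ form a continuous representation
$$
\pi_1^{\rm et}(\X_{g,n}\otimes\F)\longrightarrow GL_N(W).
$$
Its image has the same Zariski closure as the complex monodromy group of $\bV_{g,\ul}$.
\end{Th}

\section{Quantum representations and fundamental groups in characteristic $p$}\label{last}

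In this section $G=SL_m$ and $k\ge2$, so $\kappa=k+m$. We first identify the representation of Theorem~\ref{padic}, and then prove the theorems stated in the introduction.

\subsection{Comparison of two modular functors}

We use modular functors in the form given in \cite[\S~2]{Go1} and \cite[\S~2]{Go2}, which is equivalent to that of \cite{BK}. A modular functor is a collection of flat bundles on the stacks $\X_{g,n}\otimes\C$, indexed by colourings of the marked points. A zero-dimensional stack $\X_{0,2}$ is included. The collection comes with compatible horizontal isomorphisms that describe the pullbacks under the gluing, forgetful and permutation morphisms. These morphisms are induced by those of the stacks $\overline\M_{g,n}$, and they are defined over $W$. We need three known facts.

\begin{itemize}
\item[(a)] The flat bundles $\bV_{g,\ul}$ form a modular functor, see \cite{TUY} and \cite[Chapter~7]{BK}.
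\item[(b)] A modular functor defines a ribbon fusion category. Two modular functors with the same central charge and equivalent ribbon categories are isomorphic, by an isomorphism that matches the colours as the equivalence does. See \cite[\S~5]{Go1}, which is based on \cite{BK,AU1}. Here the central charge is the scalar by which the automorphisms of the root of $\mathcal H^{-2}$ act.
\item[(c)] Let $\mathcal C$ be a fusion category with the fusion rules of $SL_m$ at level $k$. Let $X$ be the object of the standard representation, and let $\iota:{\bf 1}\to X^{\otimes m}$ be non-zero. The decomposition of $X\otimes X$ gives operators $g_i$ on the tensor powers of $X$ which satisfy the Hecke relations with a parameter $q$. By Kazhdan and Wenzl \cite{KW}, $\mathcal C$ is determined by $q$ and by the scalar with which $g_m\cdots g_1$ carries ${\rm id}_X\otimes\iota$ to $\iota\otimes{\rm id}_X$. This holds up to a monoidal equivalence that preserves the labels of simple objects.
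\end{itemize}

\begin{prop}\label{ident}
Let $p$ be adapted. Then $\LL(\bV_{g,\ul})$ is isomorphic to the local system of complex horizontal sections of $\bV_{g,\ul}$.
\end{prop}
\begin{proof}
By Theorem~\ref{taylor}, all bundles of the modular functor~(a) are integral. For the bundles on $\X_{0,2}$ this is obvious. Apply $\LL$ to these bundles and to their structure isomorphisms. By item~2 of Proposition~\ref{RH}, the result is again a modular functor. Let $\mathcal C$ and $\mathcal C'$ be the ribbon categories of the old and the new modular functor.

The two modular functors agree on the zero-dimensional stacks $\X_{0,2}$ and $\X_{0,3}$, compatibly with permutations of the points. So they have the same central charge, the same fusion rules and the same twists. The braiding of $X\otimes X$ also acts on each of its two simple summands by the same scalar in $\mathcal C$ and in $\mathcal C'$.

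Thus in both categories this braiding is $\zeta g_1$, where $(g_1-q)(g_1+1)=0$, with the same $\zeta$ and $q$. By naturality of the braiding, the second invariant in~(c) equals $\zeta^{-m}$ in both. Hence there is a monoidal equivalence $\mathcal C\simeq\mathcal C'$ preserving the labels. It preserves the twists and the braiding of $X\otimes X$. Every simple object is a summand of a tensor power of $X$, so it is a ribbon equivalence. Now apply~(b).
\end{proof}

\subsection{Conformal blocks of rank two}\label{ranktwo}

Let $2\le a\le\kappa-2$. Write $a=a'+a''$ with $1\le a'\le k-1$ and $1\le a''\le m-1$. Let $\lambda$ be the hook diagram with a row of length $a'$ and a column of length $a''$. Let $\lambda'$ be obtained from $\lambda$ by adding one box to the row and one box to the column. On $\mathbb P^1$ place $\lambda$ at $0$, the standard representation at $x$ and at $1$, and the dual of $\lambda'$ at $\infty$.

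Both intermediate diagrams have level at most $k$. So the conformal block has rank $2$, and its connection is the Knizhnik--Zamolodchikov system
$$
\kappa\,\frac{df}{dx}=\Big(\frac{\Omega_0}{x}+\frac{\Omega_1}{x-1}\Big)f .
$$
The two eigenvalues of $\Omega_0$ differ by $a$, the difference of the contents of the added boxes. Those of $\Omega_1$ differ by $2$. Up to a scalar summand and a sign, $\Omega_0+\Omega_1$ is the Casimir operator of the points $0$ and $1$, so its eigenvalues also differ by $a$.

Make the residues traceless. We obtain a representation $\tau_a:\Mod_{0,4}\to SL_2(\C)$ that lifts the quantum representation. Put $\vartheta=\pi/\kappa$. The local monodromies satisfy
\begin{equation}\label{traces}
\tr T_0=\tr T_0T_1=2\cos a\vartheta,\qquad \tr T_1=2\cos2\vartheta .
\end{equation}
For any $\vartheta$ and any matrices in $SL_2(\C)$ satisfying~\eqref{traces}, the Fricke identity gives
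\begin{equation}\label{fricke}
\tr(T_0T_1T_0^{-1}T_1^{-1})-2=16\sin^2\vartheta\,(\cos^2a\vartheta-\cos^2\vartheta).
\end{equation}

\subsection{Good reduction}

\begin{Th}\label{main}
Let $G=SL_m$, $k\ge2$ and $\kappa=k+m$. Let $p$ be a prime not dividing $2m\kappa$.
\begin{enumerate}
\item If $p\equiv\pm1\pmod\kappa$, then every $\tau_{g,\ul}$ has good reduction at $p$. The image of $\pi_1^{\rm et}(\M_{g,n}\otimes\F)$ under the second arrow of~\eqref{good} is the whole $p$-adic closure of $\tau_{g,\ul}(\Mod_{g,n})$.
\item If $p\not\equiv\pm1\pmod\kappa$, then some $\tau_{0,\ul}$ with $n=4$ does not have good reduction at $p$.
\end{enumerate}
\end{Th}
\begin{proof}
{\it 1.} The prime $p$ is adapted. By Theorem~\ref{padic} and Proposition~\ref{ident}, the complex monodromy of $\bV_{g,\ul}$ factors continuously through $\pi_1^{\rm et}(\X_{g,n}\otimes W)$. The morphism $\X_{g,n}^\circ\to\M_{g,n}$ is a gerbe whose stabilizers act on $\bV_{g,\ul}$ by scalars. So the projective representation descends to $\M_{g,n}\otimes W$.

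The group $\pi_1^{\rm et}(\X^\circ_{g,n}\otimes\F)$ surjects onto $\pi_1^{\rm et}(\X_{g,n}\otimes\F)=\pi_1^{\rm et}(\X_{g,n}\otimes W)$. The topological fundamental group has dense image there. This proves the second assertion.

{\it 2.} Choose $a$ with $2\le a\le\kappa-2$ and $ap\equiv1\pmod\kappa$. Suppose that the projectivization of $\tau_a$ has good reduction. Let $\mathcal Y$ be $\mathbb P^1_W$ with orbifold points of order $2\kappa$ at $0$, $1$ and $\infty$. By~\eqref{traces}, $\tau_a$ is a representation of $\pi_1(\mathcal Y(\C))$. By purity of the branch locus, its projectivization factors through $\pi_1^{\rm et}(\mathcal Y)$. Then $\tau_a$ is $p$-adically bounded, and its finite quotients define \'etale covers of degree at most $2$ of covers with good reduction. Since $p$ is odd, these have good reduction by Grothendieck's theorem. So $\tau_a$ itself factors through $\pi_1^{\rm et}(\mathcal Y)$.

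Let $\sigma$ be an automorphism of $\overline K$ that extends the Frobenius of $W$. Apply $\sigma$ to the matrix entries of $\tau_a$. After conjugation we get a continuous representation $\pi_1^{\rm et}(\mathcal Y)\to SL_2(\oo')$, where $\oo'$ is the ring of integers of a finite extension of $K$. The automorphism $\sigma$ raises $e^{\pi i/\kappa}$ to the power $p$. So the new representation satisfies~\eqref{traces} with $\vartheta=p\pi/\kappa$.

By descent and the existence theorem, it defines a vector bundle $E$ of rank $2$ with trivial determinant on $\mathcal Y\otimes\oo'$. The stabilizers of the orbifold points act on $E$ by the local monodromies. The reduction of $E$ becomes trivial on a finite cover, so it is semistable. Hence $E_\C$ is semistable. By the theorem of Mehta and Seshadri \cite{MS}, there is a representation into $SU(2)$ with the same local conjugacy classes. For this representation the left side of~\eqref{fricke} is at most $0$. But $\cos^2a\vartheta=\cos^2(\pi/\kappa)>\cos^2\vartheta$, so the right side is positive. This is a contradiction.
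\end{proof}

\begin{Th}\label{curves}
Let $p\ge7$ and $g\ge2$.
\begin{enumerate}
\item The group $\pi_1^{\rm et}(\M_g\otimes\F)$ has a quotient which is an infinite compact $p$-adic Lie group.
\item The profinite completion of the surface group of genus $g$ has a surjection onto an infinite compact $p$-adic Lie group $H$ with the following properties. Its kernel is invariant under the mapping class group. For every curve of genus $g$ over $\overline K$ with good reduction, all covers in the corresponding $H$-tower extend to \'etale covers of the smooth model. In particular, $H$ is a quotient of the fundamental group of every smooth projective curve of genus $g$ over $\F$.
\end{enumerate}
\end{Th}
\begin{proof}
Take $m=2$ and $k=p-1$, so that $\kappa=p+1$. Item~1 of Theorem~\ref{main} applies. The quantum representations are defined over number fields \cite{AU2,Go1}. So the $p$-adic closures of their images are compact $p$-adic Lie groups. We show that they are infinite by restricting to a sphere with four holes, as in \cite{Mas}.

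Consider the representation $\tau_3$ of Section~\ref{ranktwo}. Its weights are $(2,1,1,2)$. It is irreducible, because~\eqref{fricke} is not zero. In $PGL_2(\C)$ the elements $T_0$ and $T_1$ have orders $\kappa/\gcd(\kappa,3)$ and $\kappa/2$. Since $\kappa=8$ or $\kappa\ge12$, both orders exceed $2$ and one exceeds $5$. An irreducible finite subgroup of $PGL_2(\C)$ is dihedral or has no element of order greater than $5$. A dihedral group is not generated by elements of order greater than $2$. Hence $\tau_3$ has infinite projective image.

{\it 1.} A closed surface of genus $g$ is obtained from a sphere with four holes by joining two holes with an annulus and the other two with a surface of genus $g-2$. Colour the first pair by $1$ and the second pair by $2$. The conformal blocks of the attached pieces are non-zero. By factorization, the restriction of $\tau_{g,\emptyset}$ to the mapping classes supported on the sphere contains $\tau_3$, up to scalars. So $\tau_{g,\emptyset}$ has infinite image.

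{\it 2.} Take one marked point of weight $2$. The surface group is the kernel of $\Mod_{g,1}\to\Mod_g$. Let $H$ be the closure of its image under $\tau_{g,(2)}$. The kernel of the map to $H$ is invariant, since the map extends to $\Mod_{g,1}$.

Choose a pair of pants that contains the marked point and has connected complement. Colour its boundary by $1,1,2$. The conformal block of the complement is non-zero. By factorization, the loops of the marked point inside the pair of pants act on a summand through $\tau_3$, up to scalars. Hence $H$ is infinite.

A smooth model of a curve maps to the universal curve $\M_{g,1}\otimes W$. By Theorem~\ref{main}, the $H$-tower is induced by finite \'etale covers of this stack. So it extends to the smooth model. Finally, every smooth projective curve over $\F$ lifts to $W$.
\end{proof}

\begin{nt}
For other simple groups $G$, Theorem~\ref{padic} gives a representation with good reduction and with the same Zariski closure as the quantum representation. We have not proved that the two are isomorphic. The missing step is an analogue of fact~(c) for such $G$.
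\end{nt}

\end{document}
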